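# Planar lattices do not recover from repeated forest fires

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let trees grow at rate one on $\mathbb Z^2$, and burn the infinite cluster at finitely many prescribed times. We prove that the resulting forest has a sharp and continuous percolation transition. Burning its emerging infinite cluster, however thin, again prevents percolation for a time bounded away from zero. The same holds for a general class of symmetric forests with short-range dependence, without positive association. The infinite-parameter forest-fire process therefore cannot be started from any such forest.

We deduce a description of the local limits of the $N$-parameter and Drossel–Schwabl processes through any finite number of fires. Each fire has positive density, is preceded by a supercritical period and is followed by a subcritical one.

## 1. Introduction

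In a forest-fire process on $\mathbb Z^2$, closed sites open at rate $1$, and open clusters occasionally burn, that is, close all at once. In the Drossel–Schwabl process [12] a cluster burns when lightning hits it, which happens at rate $\zeta$ per site. In the $N$-parameter process [7] it burns when its size reaches $N$.

These models were proposed as examples of self-organized criticality. As $\zeta\to0$ or $N\to\infty$, the system should settle in a critical state in which infinite clusters burn as soon as they appear. Ráth and Tóth [19] proved this on the complete graph. On a lattice, the limiting dynamics would be the *infinite-parameter process*.

Van den Berg and Brouwer [6] isolated one step of that dynamics: burn the infinite cluster of a slightly supercritical Bernoulli configuration, and ask how much growth is needed to create another. The amount tends to zero on many nonamenable graphs [3] and in high dimension [1]. Kiss, Manolescu and Sidoravicius [16] proved that in the plane it does not. Hence the planar infinite-parameter process cannot be started from the empty configuration. Van den Berg and Nolin [9] went on to show that, in the $N$-parameter process on the triangular lattice, a given site is unlikely to burn until strictly after the critical time.

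These planar results concern the first passage through criticality. They leave open that the obstruction is a transient, and that criticality sets in after a few fires have reshaped the forest. The difficulty is that a burnt forest is dependent. After one fire it is still positively associated [6, 8], but no such property is known after two, and the usual planar theory [17, 21, 4] needs it.

We show that the obstruction returns after every fire. In the statements below, a *forest* is a site percolation in a symmetric, short-range random environment. It is *subcritical* (*supercritical*) if open (closed) connections decay exponentially. A *burning evolution* is any dynamics in which sites open at rate $1$ and only infinite clusters burn. Precise definitions are in Section 2.

**Theorem 1.** *Let $\omega$ be a subcritical forest, and let $\omega^t$ be the result of letting it grow for time $t$. There exist $u\in(0,\infty)$ and $\delta>0$ such that:*

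1. *$\omega^t$ is subcritical for $t<u$, supercritical for $t>u$, and has no infinite cluster for $t=u$.*
2. *For every $s>u$, burning the infinite cluster of $\omega^s$ produces a subcritical forest.*
3. *Almost surely, in every burning evolution started from $\omega$, a fire at a time $s\in(u,u+\delta]$ is followed by no infinite cluster during $(s,u+\delta]$.*

*In particular, the infinite-parameter process started from $\omega$ exists on no interval $[0,T]$ with $T>u$.*

For the empty forest, part 3 is the result of [16]. Part 2 allows the theorem to be applied any number of times, which gives the following.

**Theorem 2.** *Start the $N$-parameter or the Drossel–Schwabl process from the empty configuration. Let $\eta$ be a subsequential local limit as $N\to\infty$ or $\zeta\to0$. There is a random sequence*
$$0=s_0<u_1<s_1<u_2<s_2<\cdots,$$
*independent of the growth clocks and ending if some $s_k$ is infinite, such that conditionally on it, for every $k$:*

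1. *There is no fire during $(s_{k-1},s_k)$. If $s_k<\infty$, the whole infinite cluster burns at time $s_k$, and it has positive density.*
2. *$\eta_t$ is subcritical for $s_{k-1}\le t<u_k$ and supercritical for $u_k<t<s_k$.*
3. *If $s_k<\infty$, then $u_{k+1}\ge u_k+\delta_k$, where $u_k$ and $\delta_k>0$ depend only on $s_1,\dots,s_{k-1}$.*

Thus, through any finite number of fires, the limit is critical only at isolated instants, and no fire occurs at those instants. This is the opposite of the mean-field behaviour. It is in line with the numerical doubts of Grassberger [15] about criticality in the plane.

The result falls short of a description for all times. We have no uniform lower bound on $\delta_k$, so we cannot exclude that infinitely many fires accumulate at a finite time, and we say nothing beyond such a time. We do not treat the stationary regime. Theorem 2 also allows $s_1=\infty$; for the $N$-parameter process, whether this always happens is Question 1 of [9].

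### Organization of the paper

Section 2 contains the definitions. Section 3 states the crossing estimates and deduces Theorems 1 and 2. Section 4 proves the box-crossing property for critical forests; the published results without positive association [5, 18] do not cover them. Section 5 bounds six-arm probabilities. Section 6 uses that bound to show that burnt crossings keep blocking.

## 2. Definitions and notation

### 2.1. The model

Sites are open (colour $1$) or closed (colour $0$). Paths of colour $1$ use nearest-neighbour steps, while paths of colour $0$ may also use diagonal steps. A cluster is a nearest-neighbour component of open sites. We write $|\cdot|$ for the supremum norm, $\Lambda_n(x)$ for the ball of radius $n$ around $x$, and $\partial A$ for the outer vertex boundary of $A$. The centre is omitted when it is $0$.

An *environment* is a random field $p\in[0,1]^{\mathbb Z^2}$ with two properties. Its law is invariant under all symmetries of $\mathbb Z^2$. Moreover, there are i.i.d. variables $(\xi_x)$, constants $C_0,c_0>0$ and functions $\varphi_r$ such that $p^{(r)}_x=\varphi_r((\xi_{x+y})_{y\in\Lambda_r})$ satisfies
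$$\mathbb P(p_x\ne p_x^{(r)})\le C_0e^{-c_0r},\qquad r\ge1.\tag{1}$$

A *forest* is a configuration distributed as $\omega_x=\mathbf 1\{U_x<p_x\}$. Here $p$ is an environment with $p\le1-q$ for some $q>0$, and the $U_x$ are uniform on $[0,1]$, independent of each other and of $\xi$. The forest is *elliptic* if also $p\ge q$. We take $p^{(r)}$ to obey the same bounds as $p$.

Let $P_p$ be the law of $\omega$ given $p$. It is a product measure, so the inequalities of Harris, van den Berg–Kesten and Reimer [20] apply to it. They need not apply to $\mathbb P$. Constants $c,C$ may depend on the forest.

Replacing $p$ by $p^{(r)}$ gives the following, which we call *quasi-independence*. Suppose some events depend on $(p,\omega)$ in subsets of $\Lambda_n$ at mutual distance greater than $2r$. Then they coincide with independent events outside an event of probability $Cn^2e^{-c_0r}$.

Let $\mathcal A^i(m,n)$ be the event that a path of colour $i$ joins $\Lambda_m$ to $\{|x|=n\}$. Colour $i$ *decays exponentially* if $\mathbb P(\mathcal A^i(0,n))\le Ce^{-cn}$. A forest is *subcritical* if colour $1$ does so, *supercritical* if colour $0$ does so, and *critical* otherwise.

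By duality, a supercritical forest has a unique infinite cluster, which contains circuits around every box. The diameters of its finite clusters have exponential tails.

Give each site an independent Poisson clock of rate $1$. The configuration $\omega^t$ is $\omega$ with all sites that ring during $(0,t]$ opened.

A *burning evolution* is a family $(\eta_t)$ in which the state of each site is right-continuous, has locally finitely many jumps, and obeys the following rule. Let $\hat\eta_t$ be $\eta_{t-}$ with any site ringing at time $t$ opened. Then $\eta_t$ is obtained from $\hat\eta_t$ by closing some of its infinite clusters, possibly none. There is a *fire* at time $t$ if at least one is closed. In the infinite-parameter process, all of them are always closed.

### 2.2. Further notation

A *crossing event* of colour $i$ asks for a path of colour $i$ from $S$ to $T$ inside $D$, where:

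- $D$ is a rectangle of aspect ratio at most $20$;
- $T$ is a side of $D$;
- $S$ is a nonempty, possibly degenerate, rectangle in the half of $D$ away from $T$.

Let $h^i(n)$ be the probability that colour $i$ crosses $[0,4n]\times[0,n]$ lengthwise. Four such crossings produce a circuit in $\Lambda_{2n}\setminus\Lambda_{n-1}$. Circuits in an annulus always surround its hole. By duality,
$$\mathbb P(\mathcal A^{1-i}(n,2n))\le4(1-h^i(n)).\tag{2}$$

## 3. Crossing estimates and consequences for forest fires

### 3.1. Crossing boxes before and after the burn

The next four statements are proved in Section 4.

**Lemma 3.** *There are a universal $\varepsilon_0>0$ and $n_0=n_0(C_0,c_0)$ with the following property. If $\mathbb P(\mathcal A^i(n,2n))\le\varepsilon_0$ for some $n\ge n_0$, then colour $i$ decays exponentially.*

In the rest of this subsection, $\omega$ is a critical elliptic forest.

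**Proposition 4.** *(a) For all $\alpha,\varepsilon>0$ there is $z>0$ such that every crossing event with $\mathbb P(A)\ge\alpha$ satisfies $\mathbb P(P_p(A)\ge z)\ge1-\varepsilon$.*

*(b) For every $J$ there is a nondecreasing $\psi:(0,1]\to(0,1]$, with $\psi(\alpha)\le\alpha$ and $\psi(\alpha)\to1$ as $\alpha\to1$, such that any collection of at most $J$ crossing events of one colour satisfies*
$$\mathbb P\Big(\bigcap_jA_j\Big)\ge\psi\big(\min_j\mathbb P(A_j)\big),\qquad \max_j\mathbb P(A_j)\ge\psi\Big(\mathbb P\Big(\bigcup_jA_j\Big)\Big).$$

**Theorem 5.** *We have $\inf_nh^i(n)>0$ for both colours.*

**Corollary 6.** *For every $A>0$ there is $\gamma>0$ such that the following holds for both colours, every $k\ge1$ and all $m\ge m_0(k)$. With probability at least $1-e^{-Ak}$,*
$$P_p\big(\Lambda_{8^km}\setminus\Lambda_m\text{ contains a circuit of colour }i\big)\ge1-e^{-\gamma k}.$$

For the last estimate we use the geometry of [16]. Let $S_n=[-3n,3n]\times[0,n]$ and $R_n=[-2n,2n]\times[0,n]$. Let $\chi$ be the union of the clusters of $S_n$ that cross it lengthwise. Let $\sigma$ be an independent Bernoulli set of density $\delta$.

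Say that $S_n$ is *breached* if some nearest-neighbour path crosses $R_n$ from bottom to top and all its sites in $\chi\cup\partial\chi$ belong to $\sigma$. Let $\mathcal M_n$ be the event that an open path crosses $[-3n,3n]\times[n/3,2n/3]$ lengthwise.

**Theorem 7.** *There are $\delta>0$ and integers $K\ge64$ and $m_0$ such that*
$$\mathbb P(\mathcal M_n\cap\{S_n\text{ is breached}\})\to0\quad\text{along }n=12K^jm_0 .$$

### 3.2. Proofs

**Proof of Theorem 1.** *Part 1.* The environment of $\omega^t$ is $1-(1-p)e^{-t}$. It satisfies (1) with the same constants as $p$, and it is elliptic for $t>0$. By Lemma 3, the subcritical times and the supercritical times form disjoint open subsets of $[0,\infty)$. The first contains $0$ and the second contains all large $t$. By monotonicity, the critical times form an interval $[t_1,t_2]\subset(0,\infty)$.

Suppose $t_1<t_2$. Given $p$, let $Z(t)$ be the probability that $\omega^t$ crosses $\Lambda_n$ horizontally, and let $I_x(t)$ be the probability that $x$ is pivotal for this event.

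Fix $k$ and cover $\Lambda_n$ by $C64^k$ boxes of radius $\lfloor8^{-k-1}n\rfloor$. A pivotal site is adjacent to an open path of diameter at least $n-1$. Apply Corollary 6 to $\omega^{t_2}$ with $A=10$. For large $n$, outside an event of probability $Ce^{-5k}$, we get $I_x(t)\le4e^{-\gamma k}$ for all $x$ and all $t\le t_2$.

The influence inequality for increasing events under product measures [10] reads
$$\sum_xI_x\ge cZ(1-Z)\log\frac1{2\max_xI_x}.$$
With Russo's formula, it shows that $\log(Z/(1-Z))$ increases by at least $c(\gamma k-\log8)(t_2-t_1)$ over $[t_1,t_2]$.

On the other hand, Theorem 5 and Proposition 4(a) give $z>0$, independent of $k$ and $n$, such that $Z(t_1)\ge z$ and $Z(t_2)\le1-z$ with probability at least $1/2$. For large $k$ this is a contradiction. So $t_1=t_2=:u$. Corollary 6 for colour $0$ shows that $\omega^u$ has no infinite cluster.

*Part 2.* Write $\omega$ and $p$ for the forest and its environment at time $s$, and $\mathcal C$ for the infinite cluster. Let $\mathcal C_n$ be the set of sites of $\Lambda_n$ joined to $\{|x|=n\}$ by open paths. Given $p$ and $\mathcal C_n$, the sites of $\Lambda_{n-1}\setminus(\mathcal C_n\cup\partial\mathcal C_n)$ are independent, with parameters $p_x$.

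Let $n\to\infty$. The burnt configuration then has the law of the forest with environment
$$p'_x=p_x\mathbf 1\{x\notin\mathcal C\cup\partial\mathcal C\},$$
sampled with new uniform variables. (Conditioning of this kind appears in [6] and, for the mean-field model, in [11].)

The field $p'$ is symmetric in law and is a function of the i.i.d. pairs $(\xi_x,U_x)$. To approximate it, replace $p$ by $p^{(r)}$, and replace "belongs to $\mathcal C$" by "is joined to distance $r$ by an open path". Finite clusters have exponential tails, so (1) holds. For the same reason the new forest is subcritical.

*Part 3.* Apply Theorem 7 to $\omega^u$, with $\sigma$ the set of sites that ring during $(u,u+\delta]$. Its density is at most $\delta$. Consider the four copies of $S_n$ obtained by rotating $[-3n,3n]\times[n,2n]$ about the origin. Let $G_n$ be the event that each satisfies its version of $\mathcal M_n$ and none is breached.

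By Theorems 5 and 7 and Proposition 4(b), $\liminf\mathbb P(G_n)>0$ along $n=12K^jm_0$. By quasi-independence and the Borel–Cantelli lemmas, infinitely many $G_n$ occur almost surely.

There is no fire up to time $u$. Suppose that a cluster burns at time $s>u$, and that $\hat\eta_{s'}$ has an infinite cluster for some $s'\in(s,u+\delta]$. Choose $n$ such that $G_n$ occurs and both clusters meet $\Lambda_{n-1}$.

The four sets $\chi$ lie in a single finite cluster $\Gamma$ of $\omega^u$, which surrounds $\Lambda_{n-1}$. The first fire to touch $\Gamma$ burns all of it. The fire at time $s$ meets $\Gamma$, so every site of $\Gamma$ has burnt by time $s$.

The cluster at time $s'$ crosses one of the four copies of $R_n$ in the short direction. Its sites in $\chi$ have burnt since time $u$. Its sites in $\partial\chi$ were closed at time $u$. All of them therefore belong to $\sigma$, and the rectangle is breached. This contradicts $G_n$.

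Finally, part 3 shows that an evolution has at most one fire in $(u,u+\delta]$. It therefore agrees with $\omega^t$ on some interval $(u,u+\varepsilon)$, and there it has an unburnt infinite cluster. So it is not an infinite-parameter process. ∎

**Proof of Theorem 2.** We use translation-invariant versions of the processes in which future rings are independent of the past; for the Drossel–Schwabl process see [14]. Encode a process by its clocks and by the successive burning times of each site, viewed in $[0,\infty]$. A local limit is a limit in law for the product topology. By Skorokhod's theorem we may assume almost sure convergence.

Fix $m$ and $T$. The probability that a cluster contained in $\Lambda_m$ burns before time $T$ tends to $0$. A site burns at most as often as its clock rings. Hence the probability that a clock in $\Lambda_m$ rings during $(s,s+\varepsilon]$, for some burning time $s\le T$ in $\Lambda_m$, is at most $|\Lambda_m|^2T\varepsilon$.

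It follows that, inside $\Lambda_m$, the fires whose times converge to a given $t$ act on $\hat\eta_t$ and remove only clusters that leave $\Lambda_m$. So $\eta$ is a burning evolution, translation invariant jointly with the clocks.

Pass to an ergodic component of this joint law. The law of the clocks is ergodic, so it is the same in almost every component. Assume that the description holds up to a deterministic time $s_{k-1}$. Then $\eta_{s_{k-1}}$ is a function of the earlier clocks, and it is a subcritical forest by Theorem 1(2).

Apply Theorem 1 to this forest, and let $u_k=s_{k-1}+u$ and $\delta_k=\delta$. Let $s_k$ be the infimum of the fire times after $s_{k-1}$. It is translation invariant, hence deterministic. There is no fire in $(s_{k-1},u_k]$ and at most one in $(u_k,u_k+\delta_k]$. Thus $s_k>u_k$.

Suppose $s_k<\infty$. Then $\hat\eta_{s_k}$ is supercritical, so its infinite cluster $\mathcal C$ contains circuits around every box. The cluster $\mathcal C$ stays intact until it burns, and it then burns all at once. While it is intact, every infinite cluster contains it. So $\mathcal C$ burns in the first fire, which occurs at time $s_k$. Theorem 1 gives the remaining assertions. ∎

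## 4. Box crossing for critical forests

### 4.1. Plan of proof

We first show that, at criticality, circuits of either colour have $P_p$-probability at least $e^{-\varepsilon r}$ at scale $r$. A circuit hides whatever lies inside it from a crossing event. So a change of the environment in a box has no more effect than conditioning on a circuit. This bounds the variance of a function of $P_p(A)$, and Proposition 4 follows.

The Efron–Stein inequality was used on a random environment in [2], and our treatment of unbounded ranges is similar in spirit to [13]. We then obtain Theorem 5 by adapting the method of good scales of Tassion [21].

We twice use *Vitali selection*: from a finite family of boxes, repeatedly keep a largest remaining box and discard those that meet it. The kept boxes are disjoint, and their doubles contain all the original centres.

### 4.2. Two lemmas

**Proof of Lemma 3.** Work on $n\mathbb Z^2$, and measure distances in units of $n$. For $j\in\{1,2,4,\dots\}$, let $\mathcal B(z,j)$ be the event that $p_y^{(jn)}\ne p_y^{(2jn)}$ for some $y\in\Lambda_{2n}(z)$. For $j=1$, add the event that the translate of $\mathcal A^i(n,2n)$ to $z$ occurs in the configuration built from $p^{(n)}$.

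The event $\mathcal B(z,j)$ depends on $(\xi,U)$ within distance $4j$ of $z$. For any given $A$, its probability is at most $e^{-Aj}$ once $\varepsilon_0$ is small and $n_0$ is large.

A path of colour $i$ from $0$ to distance $N\ge10$ yields a chain of neighbouring points $z$, each satisfying some $\mathcal B(z,j)$. Vitali selection gives a sequence of events $\mathcal B(z_l,j_l)$ on disjoint boxes, with
$$|z_1|\le8j_1,\qquad|z_{l+1}-z_l|\le8j_l+8j_{l+1}+1,\qquad17\sum_lj_l\ge N-1 .$$
Given $z_l$ and the radii, there are at most $(35j_lj_{l+1})^2$ choices for $z_{l+1}$. The probability of the path is therefore at most
$$e^{-(N-1)}\sum_{k\ge1}\Big(\sum_j35^2j^4e^{(17-A)j}\Big)^k\le e^{-(N-1)}$$
for large $A$. ∎

From now on $\omega$ is a critical elliptic forest. Let $g^i(x,r)$ be the event that $\Lambda_{2r}(x)\setminus\Lambda_r(x)$ contains a circuit of colour $i$. Call $(x,r)$ *cheap* if $P_p(g^i(x,r))\ge e^{-\varepsilon r}$ for both colours.

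**Lemma 8.** *For some $\varepsilon\in(0,c_0/40)$, we have $\mathbb P((0,r)\text{ is not cheap})\le Ce^{-40\varepsilon r}$.*

*Proof.* Fix a colour, and let $\tau(x,y)=-\log P_p(x\leftrightarrow y)$ for connections of that colour. By Harris's inequality $\tau$ is subadditive, and $\tau(x,y)\le(2|x-y|+1)\log(1/q)$. By Kingman's theorem, $\tau(0,kz)/k$ converges in $L^1$ to a constant $\mu(z)$. Subadditivity and symmetry give $\mu(z)\ge\mu(e_1)|z|$.

Suppose $\mu(e_1)>0$. Take $n=Nk$ with $N$ large and fixed, and approximate points of $\Lambda_{2n}$ by points of $k\mathbb Z^2$. With probability tending to $1$ as $k\to\infty$, we have $\tau(x,y)\ge\mu(e_1)n/4$ whenever $|x|\le n$ and $|y|=2n$. Then $\mathbb P(\mathcal A^i(n,2n))\to0$, which contradicts Lemma 3. Hence $\mu(e_1)=0$.

Fix $\beta>0$. Let $\tau_M(y,\cdot)$ be defined using paths in $\Lambda_M(y)$ only. We can choose $\ell\le M$ so that
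$$X_y=\tau_M(y,y+\ell e_1)+\tau_M(y,y+\ell e_2)$$
has mean at most $\beta\ell$. Always $X_y\le4\ell\log(1/q)$.

Consider the square contours $\{|x|=k\}$ with $k\in\ell\mathbb Z$ and $r+M<k\le2r-M$. For large $r$ there are at least $r/(2\ell)$ of them. Joining consecutive points of $\ell\mathbb Z^2$ along any one of them produces a circuit. Harris's inequality and averaging over the contours give
$$-\log P_p(g^i(0,r))\le\frac{2\ell}r\sum_yX_y,\tag{3}$$
where the sum is over the at most $25r^2/\ell^2$ such points.

Let $m$ be a power of $2$ of order $r^{1/4}$, and let $X'_y$ be $X_y$ computed in $p^{(m)}$. These variables have range of dependence $O(m)$. By Hoeffding's inequality on $O(m^2)$ independent subfamilies, $\sum X'_y\le50\beta r^2/\ell$ outside an event of probability $Ce^{-cr^{3/2}}$.

If $X_y\ne X'_y$, then $p_z^{(\rho)}\ne p_z^{(2\rho)}$ for some $z\in\Lambda_M(y)$ and some dyadic $\rho\ge m$. This event depends on $\xi$ in $\Lambda_{2\rho}(z)$ and has probability at most $2C_0e^{-c_0\rho}$. Vitali selection gives such events on disjoint boxes, with parameters $\rho_j$, such that at most $\sum_j(11\rho_j/\ell)^2$ points $y$ have $X_y\ne X'_y$.

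The probability that some disjoint family has $\sum\rho_j>\sqrt\beta\,r$ is at most
$$e^{-c_0\sqrt\beta r/2}\prod_{z\in\Lambda_{2r}}\Big(1+\sum_{\rho\ge m}2C_0e^{-c_0\rho/2}\Big)\le Ce^{-c_0\sqrt\beta r/2}.$$
Outside these two events, (3) is at most $C_1\beta r$, where $C_1$ depends only on $q$. Take $\varepsilon=C_1\beta$, with $\beta$ so small that $c_0\sqrt\beta/2\ge40\varepsilon$ and $\varepsilon<c_0/40$. ∎

### 4.3. Proof of Proposition 4

**Lemma 9.** *There is $V<\infty$ such that, if $E$ is a crossing event or the complement of one, then $F(p)=\sqrt{1+\log(1/P_p(E))}$ has variance at most $V$.*

*Proof.* Let $Y_s(x)$ be the oscillation of $F$ as the coordinates of $p$ in $B=\Lambda_s(x)$ range over $[q,1-q]$. It is a function of $p$ outside $B$. Changing $p$ in $B$ changes $P_p(E)$ by a factor of at most $q^{-|B|}$. Hence $Y_s(x)\le Cs^2$.

*Step 1.* We prove that
$$\sum_x\mathbf 1\{(x,s)\text{ is cheap}\}\,Y_s(x)^2\le Cs^6e^{2\varepsilon s}.\tag{4}$$
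Let $D,S,T$ define the crossing event. Only points $x$ with $B\cap D\ne\emptyset$ contribute. Call $x$ *regular* if $\Lambda_{2s}(x)$ contains no corner of $D$ or $S$, meets at most one side of $D$, and meets at most one of $S$ and $T$. At most $Cs^2$ contributing points are not regular, and together they contribute at most $Cs^6$.

Let $x$ be regular. We claim that on either event $g^i=g^i(x,s)$, the occurrence of $E$ does not depend on the sites of $B$. Indeed, the circuit contains an arc in $D$ that separates $B\cap D$ from $D\setminus\Lambda_{2s}(x)$.

- If the arc has the colour of the crossing, any crossing through $B$ can be rerouted along it. If $S$ or $T$ enters the enclosed region, then it meets the arc, being connected and having a corner outside.
- If the arc has the other colour, no crossing enters $B$, since one of $S$ and $T$ lies outside $\Lambda_{2s}(x)$.

Let $p'$ agree with $p$ outside $B$. By the claim and Harris's inequality, $P_{p'}(E)$ lies between $P_p(E\mid g^0)$ and $P_p(E\mid g^1)$. With $Q=P_p(\cdot\mid E)$, Bayes's formula gives
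$$\Big|\frac{P_{p'}(E)}{P_p(E)}-1\Big|\le b_x:=\sum_{i=0,1}\frac{|Q(g^i)-P_p(g^i)|}{P_p(g^i)}.$$
Use this when $b_x\le1/2$, and the factor $q^{-|B|}$ otherwise. In both cases the logarithm of the ratio is at most $Cs^2b_x$ in absolute value. Hence $Y_s(x)\le Cs^2b_x/F(p)$.

Split the points $x$ into $(4s+1)^2$ classes, within each of which the boxes $\Lambda_{2s}(x)$ are disjoint. Relative entropy with respect to a product measure is superadditive over disjoint sets of coordinates. The relative entropy of $Q$ with respect to $P_p$ is $\log(1/P_p(E))\le F(p)^2$. By Pinsker's inequality, the sum over one class satisfies
$$\sum_x\big(Q(g^i(x,s))-P_p(g^i(x,s))\big)^2\le F(p)^2 .$$
For cheap $(x,s)$ we have $P_p(g^i)\ge e^{-\varepsilon s}$, and (4) follows.

*Step 2.* Fix $x$, and let $r,r'$ range over powers of $2$. Let $\mathcal D_r$ be the event that $p_y^{(r)}\ne p_y^{(2r)}$ for some $y\in\Lambda_{8r}(x)$, or that $(x,r)$ is not cheap for $p^{(r)}$. Let $\mathcal O_r$ be the $\sigma$-field generated by $\xi$ outside $\Lambda_{10r}(x)$.

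Let $\hat{\mathcal D}_1$ be the sure event. For $r>1$ put
$$\hat{\mathcal D}_r=\mathcal D_r\cup\big\{\mathbb P(\mathcal D_r\mid\mathcal O_{r'})>1/r\text{ for some }r'\le r\big\}.$$
This event is independent of $\mathcal O_r$. By (1), Lemma 8 and Markov's inequality, $\mathbb P(\hat{\mathcal D}_r)\le Cr^4e^{-40\varepsilon r}$. Let $R=R(x)$ be the largest $r$ for which it occurs.

Define $\tilde p_y=p_y^{(r')}$ when $4r'<|y-x|\le8r'$. Outside $\Lambda_{16r}(x)$, the field $\tilde p$ is $\mathcal O_r$-measurable. Let $\mathcal N_r$ be the event that no $\mathcal D_{r'}$ with $r'\ge4r$ occurs. On $\mathcal N_r$, the pair $(x,16r)$ is cheap and $p=\tilde p$ outside $\Lambda_{16r}(x)$.

On $\{R=r\}$, both $\mathcal N_r$ and $\mathcal G_r=\{\mathbb P(\mathcal N_r\mid\mathcal O_r)\ge1/2\}$ occur, the latter because $\sum_{r'\ge4r}1/r'\le1/2$. Write $Y=Y_{16r}(x)$, and let $\tilde Y$ be its value at $\tilde p$. Then
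$$\begin{aligned}\mathbb E[\mathbf 1_{R=r}Y^2]&\le\mathbb P(\hat{\mathcal D}_r)\,\mathbb E[\mathbf 1_{\mathcal G_r}\tilde Y^2]\le2\,\mathbb P(\hat{\mathcal D}_r)\,\mathbb E[\mathbf 1_{\mathcal N_r}\tilde Y^2]\\&\le Cr^4e^{-40\varepsilon r}\,\mathbb E\big[\mathbf 1\{(x,16r)\text{ is cheap}\}Y^2\big].\end{aligned}\tag{5}$$

Resample $\xi_x$, and let $R'$ be the new value of $R$. The old and new environments both equal $\tilde p$ outside $\Lambda_{16\max(R,R')}(x)$. The Efron–Stein inequality, followed by (5) and (4), gives
$$\operatorname{Var}F\le\sum_x\mathbb E\big[Y_{16R(x)}(x)^2\big]\le C\sum_rr^{10}e^{-8\varepsilon r}<\infty .\qquad∎$$

**Proof of Proposition 4.** If $\mathbb P(A)\ge\alpha$, then $P_p(A)\ge\alpha/2$ with probability at least $\alpha/2$. Lemma 9 and Chebyshev's inequality bound the mean of $F$, and then its upper tail. This proves (a).

For intersections, (a) and Harris's inequality give a positive lower bound. The union bound gives one that tends to $1$.

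For unions, $\alpha/J$ is a positive lower bound. Now suppose that the union has probability at least $1-\beta$. Harris's inequality gives $\mathbb E\prod_jP_p(A_j^c)\le\beta$. So for some $j$, we have $P_p(A_j^c)\le(2\beta)^{1/J}$ with probability at least $1/(2J)$. Apply Lemma 9 to $A_j^c$. As $\beta\to0$, the mean of $F$ tends to infinity while its variance stays bounded. Hence $\mathbb P(A_j^c)\to0$, uniformly over the events. ∎

### 4.4. Proof of Theorem 5

By (2) and Lemma 3,
$$h^i(n)\le1-\varepsilon_0/4\qquad(n\ge n_0).\tag{6}$$

Let $\mathbb H=\{x_1\le0\}$. Let $\mathcal E^i(S,n)$ be the event that a path of colour $i$ in $\mathbb H$ joins $S$ to $\{|x|=n\}$.

Let $S\subset\mathbb H\cap\Lambda_n$ be a rectangle. A *connector* for $(S,n)$ is an event on which some connected set of colour $i$ in $\Lambda_{2n}$ does two things. It meets every path in $\mathbb H$ from $S$ to the outside of $\Lambda_{2n}$. It also meets the mirror image of every such path in a fixed line, either $x_1=0$ or $x_1=-n$. Paths are regarded as curves; two paths of one colour that meet are connected.

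**Lemma 10.** *Suppose that $\mathbb P(\mathcal E^i(S,101n))\ge\alpha$, and let $\mathcal K$ be a connector for $(S,n)$.*

*(a) If $\mathcal K$ is an intersection of at most five crossing events of colour $i$, each of probability at least $\alpha$, then $h^i(200n)\ge\phi(\alpha)>0$.*

*(b) There is $\kappa\in(0,1/2)$ such that, for $n\ge n_0$, one cannot have both $\alpha\ge1-\kappa$ and $\mathbb P(\mathcal K)\ge1-5\kappa$.*

*Here $\phi$ and $\kappa$ depend only on the forest.*

*Proof.* Follow the path until it hits the line $x_1=-90n$ or its vertical extent reaches $100n$. For some $|j|\le102$, one of the following occurs:

- a vertical crossing of $[-90n,0]\times[jn,(j+99)n]$;
- a path from $S$ to the left side of $[-90n,0]\times[jn,(j+101)n]$, inside that rectangle.

By Proposition 4(b), one of these crossing events has probability at least $\psi(\alpha)$.

If it is of the second kind, intersect it with its mirror image and with $\mathcal K$. This produces a lengthwise crossing of a fixed $178n\times107n$ rectangle. In both cases, then, some rectangle of width $90n$ or $107n$ and aspect ratio at least $1.1$ is crossed lengthwise with controlled probability.

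A bounded number of translates of this crossing, linked by transverse crossings of the squares in which they overlap, cross $[0,800n]\times[0,200n]$. Proposition 4(b) gives (a). In the setting of (b), the union bound shows that all these probabilities tend to $1$ as $\kappa\to0$. This contradicts (6). ∎

**Lemma 11.** *For every $\alpha>0$ there is $L$ such that, for all $s\ge1$,*
$$h^i(s)\ge\alpha\quad\Longrightarrow\quad\mathbb P\big(\mathcal E^i(\mathbb H\cap\Lambda_{s-1},Ls)\big)<\alpha .$$

*Proof.* Suppose that both probabilities are at least $\alpha$. Four crossings forming a circuit at scale $s$ are a connector for every $n\ge s$. By Lemma 10(a) and Proposition 4(b), there is $\alpha'>0$ with the following property. Whenever $m\in200\mathbb N$ and $200s\le m\le Ls$, the annulus $\Lambda_{2m}\setminus\Lambda_{m-1}$ contains a circuit of colour $i$ with probability at least $\alpha'$.

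Choose $k$ and $N$ with $(1-\alpha')^k<\kappa$ and $(1-\kappa)^N<\alpha/2$. Let $m_0$ be a large fixed multiple of $200s$, and set $m_l=10^{(k+4)l}m_0$ and $n_l=10^km_l$. Take $L=m_N/s$.

The assumed path implies all the events $\mathcal E^i(\mathbb H\cap\Lambda_{m_l-1},101n_l)$ with $l<N$. By quasi-independence, one of them has probability at least $1-\kappa$. For that $l$, with probability at least $1-2\kappa$ there is a circuit at one of the scales $10^jm_l$, $j<k$. This is a connector, and it contradicts Lemma 10(b). ∎

**Proof of Theorem 5.** Let $\psi$ be given by Proposition 4(b) with $J=3\cdot101^5+2$. Choose $c_1\in(0,1/2)$ with $\psi(1-c_1)\ge1-\kappa$. Set $\alpha_+=1-\kappa$ and $\alpha_-=\psi(c_1)$.

Let $I_b=\{0\}\times[-b,b]$. For each colour $i$ and each $\alpha\in\{\alpha_-,\alpha_+\}$, define
$$\beta^i_\alpha(n)=\min\{b\ge0:\ b=n\ \text{ or }\ \mathbb P(\mathcal E^i(I_b,n))\ge\alpha\}.$$
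These four functions are nondecreasing and at most $n$. By Lemma 11 with $s=1$, they are at least $1$ for large $n$. Call $k$ *good* if all four satisfy $\beta(101^{k+1})\le101^5\beta(101^k)$.

*Good scales have long crossings.* Let $k$ be good and large, and put $n=101^k$. Suppose that colour $i$ crosses $Q=[-2n,0]\times[-n,n]$ horizontally with a probability $y$ satisfying $\psi(y)\ge\alpha$, where $\alpha\in\{\alpha_-,\alpha_+\}$. Put $b=\beta^i_\alpha(n)$ and $B=\beta^i_\alpha(101n)$.

Cover the right side of $Q$ by at most $3\cdot101^5$ translates of $I_{b-1}$, which together cover $I_B$, and by the two parts above and below $I_B$. By the definition of $b$, a crossing that ends in a given translate of $I_{b-1}$ has probability less than $\alpha$. So Proposition 4(b) shows that a crossing ending in one of the two outer parts has probability at least $\alpha$. In particular $B<n$, and therefore $\mathbb P(\mathcal E^i(I_B,101n))\ge\alpha$.

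Intersect the four reflections of this crossing event with a vertical crossing of $Q$. We obtain a connected set in $Q$ that touches both vertical sides above height $B$ and below height $-B$. This is a connector for $(I_B,n)$, with mirror line $x_1=-n$.

For $\alpha=\alpha_+$, this contradicts Lemma 10(b). So both colours cross $Q$ with probability less than $1-c_1$. By duality, both cross it with probability at least $c_1$. We may therefore take $\alpha=\alpha_-$, and Lemma 10(a) gives
$$h^i(200\cdot101^k)\ge\phi(\alpha_-),\qquad i=0,1.\tag{7}$$

*Good scales have bounded gaps.* At an index that is not good, the product of the four functions grows by a factor greater than $101^5$. The product never exceeds $n^4$. Hence, if all four functions are at least $101^{k-d}$ at $n=101^k$, then $[k,k+4d]$ contains a good index. Taking $d=k$ shows that arbitrarily large good indices exist.

If $k$ is good and large, (7) and Lemma 11 give a constant $d\ge1$ such that all four functions are at least $101^k$ at $n=101^{k+d}$. So $[k+d,k+5d]$ contains a good index.

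Overlapping rectangles and Proposition 4(b) now extend (7) to all large scales. Ellipticity handles the remaining ones. ∎

**Proof of Corollary 6.** Consider the $k$ annuli $\Lambda_{4\cdot8^jm}\setminus\Lambda_{2\cdot8^jm-1}$, $0\le j<k$. Fix $\beta>0$. By Theorem 5, Proposition 4(a) and Harris's inequality, there is $z>0$ such that each annulus satisfies $P_p(\text{circuit})\ge z$ with probability at least $1-\beta$.

By quasi-independence, at least half of the annuli fail this with probability at most $2^k\beta^{k/2}+o(1)$ as $m\to\infty$. Otherwise $P_p(\text{no circuit})\le(1-z)^{k/2}$. Take $\beta$ small. ∎

## 5. Arm events

Let $\mathcal A_6(x;m,n)$ be the event that six disjoint paths cross $\Lambda_n(x)\setminus\Lambda_m(x)$, with colours $0,1,0,0,1,0$ in cyclic order. Define $\mathcal A_5$ in the same way with colours $1,0,0,1,0$. As in [16], $\mathcal A_6^*$ is the event that $\mathcal A_6$ can be made to occur by changing the configuration in one box of radius $3$.

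For Bernoulli percolation, the next bound follows from the known five-arm exponent, which rests on arm separation. We give a direct argument instead.

**Proposition 12.** *For a critical elliptic forest there are $C,\lambda>0$ such that, for every power $K$ of $2$,*
$$\limsup_{m\to\infty}\mathbb P(\mathcal A_6^*(m,Km))\le CK^{-2-\lambda}.$$

*Proof.* Take first $K=8^k$, with $k$ large. Fix $\nu\in(0,1/10)$ and put $\rho=8^{\lceil\nu k\rceil}$. We begin by showing that, for large $m$,
$$\mathbb P(\mathcal A_5(m,Km))\le C_\nu\rho^8K^{-2}.\tag{8}$$

Let $Q=\Lambda_{Km/2}$ and $Q'=\Lambda_{Km/(2\rho)}$. Consider the points $z\in m\mathbb Z^2$ for which $B_z^+=\Lambda_{3\rho^3m}(z)$ lies in $Q'$. There are at least $cK^2/\rho^2$ of them. Put $B_z=\Lambda_{2\rho m}(z)$.

We use the annulus $Q\setminus Q'$ and, around each $z$, the three annuli with inner and outer radii
$$(m,\rho m),\qquad(3\rho m,3\rho^2m),\qquad(3\rho^2m,3\rho^3m).$$
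Apply Corollary 6 with $A=20/\nu$. Outside an event of probability $CK^{-3}$, each of these annuli contains a circuit of either given colour with $P_p$-probability at least a constant $a=a(\nu)>0$. Fix such a $p$.

Represent sites by octagons and faces by small closed squares. An *interface* is a boundary curve between open and closed tiles. Let $\mathcal V_z$ be the event that:

- some cluster $L$ of $Q$ joins the boundary of $Q$ to $B_z$; and
- some interface started on the boundary of $Q$ reaches $B_z$ before touching $\bar L=L\cup\partial L$.

*Step 1: $P_p(\mathcal V_z)\ge aP_p(\mathcal A_5(z;m,Km))$.* Let $\mathcal V'_z$ be defined like $\mathcal V_z$, but with $L$ a cluster of $Q\setminus\Lambda_m(z)$. Five arms give crossings $o_1,c_1,c_2,o_2,c_3$ of this annulus, where the $o_j$ are open and the $c_j$ are closed. We may assume that $c_1$ and $c_2$ do not cross.

The cluster of $o_1$ and its boundary stay in the sector from $c_3$ to $c_1$. An interface crosses the annulus in the disjoint sector from $c_2$ to $o_2$. So $\mathcal V'_z$ occurs.

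Given the sites outside $\Lambda_{\rho m}(z)$, the event $\mathcal V'_z$ is decreasing. Together with a closed circuit in the first annulus around $z$, it implies $\mathcal V_z$. Harris's inequality proves the claim.

*Step 2: few of the events $\mathcal V_z$ occur.* Fix a site $v$ and a starting point $e$ on the boundary of $Q$. Reveal the cluster $L$ of $v$ in $Q$, together with $\partial L$. Then explore the interface from $e$, stopping when it touches $\bar L$ or returns to the boundary.

Suppose that the exploration is about to enter, for the first time, a box $B_z$ that meets $L$. Call the sites unrevealed at this moment *new*. With conditional probability at least $a^2$, the second annulus around $z$ has a colour-$1$ circuit in the configuration where all revealed sites are declared open, and the third has a colour-$0$ circuit when they are declared closed.

On this event, the exploration stops before leaving $B_z^+$. To see this, extend the past of the interface through $B_z$ to $\bar L$, and then through $\bar L$ to $v$. The resulting curve divides $Q$ into two parts. The open sites along the past lie in one part, and the closed sites along the past lie in the other.

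A last passage of the interface from $B_z$ to the outside of $B_z^+$ would lie in one part. Along it, the sites of one colour would all be new. They would form a path of that colour across both annuli, which one of the two circuits forbids.

The exploration enters at most $C\rho^6$ boxes $B_{z'}$ while it stays in $B_z^+$. Hence, given that $L$ and the interface both reach $Q'$, the expected number of boxes that meet $L$ and are entered is at most $C\rho^6/a^2$.

Now sum over $e$, and over those $v$ that are the first boundary site of their cluster in a fixed order. This last condition is determined by $L$. The number of pairs for which both $L$ and the interface reach $Q'$ is at most $2N^2$, where $N$ is the number of clusters of $Q\setminus Q'$ that cross it. The van den Berg–Kesten inequality gives $P_p(N\ge j)\le(1-a)^j$.

Therefore $\sum_zP_p(\mathcal V_z)\le C_\nu\rho^6$. Step 1 and translation invariance give (8).

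*Step 3: the sixth arm and the defect.* By Reimer's inequality, $P_p(\mathcal A_6)$ is at most $P_p(\mathcal A_5)$ times the $P_p$-probability of one closed arm. Corollary 6 with $A=10$ then gives, for large $m$,
$$\mathbb P(\mathcal A_6(m,Km))\le e^{-\gamma k}\,\mathbb P(\mathcal A_5(m,Km))+e^{-10k}.$$
The constant $\gamma$ does not depend on $\nu$. Choosing $\nu$ small in (8) bounds the right side by $CK^{-2-2\lambda}$ for some $\lambda>0$. By monotonicity, this extends to all powers $K$ of $2$.

Finally, $\mathcal A_6^*(m,Km)$ implies $\mathcal A_6(m,2^{j-1}m)\cap\mathcal A_6(2^{j+2}m,Km)$ for some $0\le j\le\log_2K$. Here an event is omitted if its annulus is empty. By quasi-independence, the defect costs a factor of at most $C(1+\log K)$. ∎

## 6. Proof of Theorem 7

We use one deterministic lemma from [16]. In place of the summation in that paper, we use an induction on scales. An inductive approach to passage points was introduced for Bernoulli percolation in [9].

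Suppose that $S_n$ has an open lengthwise crossing. Call a nearest-neighbour path from the bottom to the top of $S_n$ *admissible* if all its sites in $\chi\cup\partial\chi$ lie in $\sigma\cap R_n$. If admissible paths exist, take the leftmost among those with the fewest such sites. These sites are the *passage points*.

**Lemma 13** ([16, Lemma 16(i)])**.** *Suppose that $\Lambda_R(y)\subset S_n$, that $\Lambda_r(y)$ contains a passage point, and that $\Lambda_R(y)\setminus\Lambda_r(y)$ contains none. Then $\omega\in\mathcal A_6^*(y;r,R)$.*

Suppose $\Lambda_{3m}(z)\subset S_n$. Let $\mathcal P(z,m)$ be the event that some pair $(\omega',\sigma')$, equal to $(\omega,\sigma)$ on $\Lambda_{3m}(z)$, has a passage point in $\Lambda_m(z)$. This event depends only on $\Lambda_{3m}(z)$. Let $f(m)$ be the supremum of its probability over $n$ and $z$. Passage points belong to $\sigma$, so
$$f(m)\le(2m+1)^2\delta.\tag{9}$$

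Let $K\ge64$ be a power of $2$, and put $M=Km$. Suppose that $\mathcal P(z,M)$ occurs. Take a corresponding pair $(\omega',\sigma')$, and a point $y\in m\mathbb Z^2$ within distance $m$ of one of its passage points in $\Lambda_M(z)$. There are two cases.

- The annulus $\Lambda_M(y)\setminus\Lambda_{32m}(y)$ contains a passage point. Then $\mathcal P(y,m)\cap\mathcal P(y',m)$ occurs for some $y'\in m\mathbb Z^2$ with $31m\le|y-y'|\le M+m$.
- It contains none. Then $\mathcal P(y,m)\cap\mathcal A_6^*(y;32m,M)$ occurs, by Lemma 13.

All these events depend only on $\Lambda_{3M}(z)$, so they hold for $(\omega,\sigma)$ as well. Quasi-independence gives
$$f(Km)\le CK^4f(m)^2+CK^2\,\mathbb P(\mathcal A_6^*(32m,Km))\,f(m)+e_K(m),$$
where $e_K(m)\to0$ as $m\to\infty$, uniformly in $\delta$.

By Proposition 12, we can fix $K$ so that the coefficient of $f(m)$ is at most $1/4$ for all large $m$. Put $\beta=1/(4CK^4)$. Choose $m_0$ so large that, for $m\ge m_0$, this coefficient bound holds and $e_K(m)\le\beta/2$. By (9), choose $\delta$ so that $f(m_0)\le\beta$.

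Let $m_j=K^jm_0$. By induction, $f(m_j)\le\beta$ and
$$f(m_{j+1})\le\tfrac12f(m_j)+e_K(m_j).$$
Hence $f(m_j)\to0$.

Now take $n=12m_j$, and suppose that $\mathcal M_n$ occurs and $S_n$ is breached. An admissible path exists, and every such path meets the open crossing of the middle third of $S_n$. So there is a passage point in $[-2n,2n]\times[n/3,2n/3]$.

This rectangle is covered by a bounded number of boxes $\Lambda_{m_j}(z)$ with $\Lambda_{3m_j}(z)\subset S_n$. Therefore
$$\mathbb P(\mathcal M_n\cap\{S_n\text{ is breached}\})\le Cf(m_j)\longrightarrow0.\qquad∎$$

## References

1. D. Ahlberg, H. Duminil-Copin, G. Kozma and V. Sidoravicius. Seven-dimensional forest fires. *Ann. Inst. Henri Poincaré Probab. Stat.* 51 (2015).
2. D. Ahlberg, S. Griffiths, R. Morris and V. Tassion. Quenched Voronoi percolation. *Adv. Math.* 286 (2016).
3. D. Ahlberg, V. Sidoravicius and J. Tykesson. Bernoulli and self-destructive percolation on non-amenable graphs. *Electron. Commun. Probab.* 19 (2014).
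4. R. Baldasso. No infinite clusters at criticality for two-dimensional dependent percolation under abstract hypotheses. arXiv:2607.13308.
5. V. Beffara and D. Gayet. Percolation without FKG. arXiv:1710.10644.
6. J. van den Berg and R. Brouwer. Self-destructive percolation. *Random Structures Algorithms* 24 (2004).
7. J. van den Berg and R. Brouwer. Self-organized forest-fires near the critical time. *Comm. Math. Phys.* 267 (2006).
8. J. van den Berg, R. Brouwer and B. Vágvölgyi. Box-crossings and continuity results for self-destructive percolation in the plane. In *In and Out of Equilibrium 2*, Birkhäuser (2008).
9. J. van den Berg and P. Nolin. A 2D forest fire process beyond the critical time. arXiv:2210.05642.
10. J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial. The influence of variables in product spaces. *Israel J. Math.* 77 (1992). For the form used here, see G. Grimmett, *Probability on Graphs*, Chapter 4.
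11. E. Crane, B. Ráth and D. Yeo. Age evolution in the mean field forest fire model via multitype branching processes. *Ann. Probab.* 49 (2021).
12. B. Drossel and F. Schwabl. Self-organized critical forest-fire model. *Phys. Rev. Lett.* 69 (1992).
13. M. Duerinckx and A. Gloria. Multiscale functional inequalities in probability: constructive approach. *Ann. H. Lebesgue* 3 (2020).
14. M. Dürre. Existence of multi-dimensional infinite volume self-organized critical forest-fire models. *Electron. J. Probab.* 11 (2006).
15. P. Grassberger. Critical behaviour of the Drossel–Schwabl forest fire model. *New J. Phys.* 4 (2002).
16. D. Kiss, I. Manolescu and V. Sidoravicius. Planar lattices do not recover from forest fires. *Ann. Probab.* 43 (2015), 3216–3238.
17. L. Köhler-Schindler and V. Tassion. Crossing probabilities for planar percolation. *Duke Math. J.* 172 (2023).
18. S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. Köhler-Schindler. The phase transition for planar Gaussian percolation models without FKG. *Ann. Probab.* 51 (2023).
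19. B. Ráth and B. Tóth. Erdős–Rényi random graphs + forest fires = self-organized criticality. *Electron. J. Probab.* 14 (2009).
20. D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.* 9 (2000).
21. V. Tassion. Crossing probabilities for Voronoi percolation. *Ann. Probab.* 44 (2016).
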